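\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Level repulsion for the Anderson Hamiltonian]
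{Level repulsion and smooth eigenvalue densities for the two-dimensional Anderson Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of the white noise Anderson Hamiltonian on the square two-torus repel each other with exactly the exponents of the Gaussian orthogonal ensemble, at every energy and every disorder strength. Each correlation function is the Vandermonde product times a strictly positive function which is smooth on the closed Weyl chamber. The main step is a quantitative form of Arnold's transversality hypothesis, which gives inverse moments of all orders for the Malliavin matrix of a spectral cluster. The proof combines a Carleman estimate, a small-ball estimate, and the logarithmic singularity of the Green function.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the joint law of finitely many eigenvalues of the Anderson Hamiltonian
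\begin{equation}\label{H}
\HH=-\Delta+\xi \qquad\text{on } \TT=\RR^2/\ZZ^2 .
\end{equation}
Here $\xi$ is a real white noise with covariance $\gamma^2\delta(x-y)$. The number $\gamma>0$ is arbitrary, so by scaling we cover square tori of every size. The operator is understood after renormalization. Its eigenvalues, counted with multiplicity, are $\la_1\le\la_2\le\dots$, and $\NN(J)$ is the number of them in a set $J$.

The operator \eqref{H} was constructed by Allez and Chouk \cite{AC}, and in other geometries in \cite{BDM,Lab,MZ,Mou}. The tails of its eigenvalues \cite{AC,Lab}, their large-volume asymptotics \cite{CZ}, and the Weyl law \cite{Mou} are known. A single eigenvalue has a smooth density because the mean of $\xi$ is an independent Gaussian shift, but this says nothing about spacings. For lattice models, Minami's estimate \cite{Min} and its extensions \cite{BHS,GV} give $\PP(\NN(J)\ge n)\le C|J|^n$. Dietlein and Elgart \cite{DE} proved weaker spacing estimates for continuum alloy-type models near the bottom of the spectrum. These bounds do not detect repulsion. Random matrix statistics have recently been obtained in a limit of weak disorder and large volume \cite{Univ}, which is a different regime from a fixed operator with fixed disorder. For a fixed operator even the boundedness of joint densities is delicate. Aizenman and Warzel \cite{AW} showed that it fails for a two-site model. They asked whether more random variables remove the singularity, and whether overlapping eigenfunctions typically have distinguishable profiles.

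We determine the regularity of the joint law and the order of repulsion for \eqref{H}. Put
\[
\WW_n=\{E\in\RR^n:E_1\le\dots\le E_n\},\qquad \VV(E)=\prod_{i<j}(E_j-E_i).
\]
We prove (Theorem \ref{main}) that the $n$-point correlation function equals
\[
\VV(E)\,F_n(E),\qquad\text{where } F_n\in C^\infty(\WW_n) \text{ and } F_n>0 \text{ on } \WW_n,
\]
the walls of the chamber included. Consequently, for all $n$, $E\in\RR$ and $\gamma$,
\begin{equation}\label{rep}
\PP\big(\NN([E,E+s])\ge n\big)=c_n(E)\,s^{n(n+1)/2}\,(1+O(s)),\qquad c_n(E)>0,
\end{equation}
as $s\to0$. Moreover, every vector $(\la_{i_1},\dots,\la_{i_n})$ with $i_1<\dots<i_n$ has a density of the form $\VV F$ with $F$ smooth. This settles the counterparts of both questions of \cite{AW} for \eqref{H}. The constants depend on $\gamma$, and we make no claim about the infinite-volume limit.

The exponent in \eqref{rep} is the one predicted by the dimension count of von Neumann and Wigner \cite{NW}. That count presupposes Arnold's transversality hypothesis \cite{Arn}. For perturbations by potentials, the hypothesis says that eigenfunctions $\ph_1,\dots,\ph_N$ with a common eigenvalue satisfy no relation $Q_c=0$, where
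\begin{equation}\label{Q}
Q_c=\sum_{i,j}c_{ij}\ph_i\ph_j,\qquad c=c^\top\ne0 .
\end{equation}
Colin de Verdi\`ere \cite{CdV} showed that transversality can fail. Greilhuber and Kepplinger \cite{GK} proved that, for smooth Riemannian metrics, it fails only on a set of infinite codimension. Their theorem is qualitative, and smoothness is essential in its proof.

In probabilistic terms, $\|Q_c\|_2^2$ is the Malliavin form of a cluster of eigenvalues, and we need its inverse moments of all orders. No deterministic lower bound exists. For example, the eigenfunctions of $-\Delta$ satisfy
\[
\cos^2 2\pi x_1+\sin^22\pi x_1-\cos^22\pi x_2-\sin^22\pi x_2=0,
\]
and $-\Delta$ lies in the support of the law of $\HH$. There is also no filtration to which Norris's lemma (see \cite{Nua}) could be applied. We work instead with the first variation of \eqref{Q} under $\xi\mapsto\xi+h$. Up to sign and a finite-rank term, this is
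\begin{equation}\label{D}
\DD h=2\sum_{i,j}c_{ij}\,\ph_i\,R_j(h\ph_j),
\end{equation}
where $R_j$ is the resolvent at the $j$-th eigenvalue with the cluster removed.

The proof rests on three ingredients.
\begin{enumerate}
\item[1.] Outside an event of probability $O(\eps^p)$, the operator $\HH$ is a divergence-form operator plus a potential of $L^2$ norm $K=O(\sqrt{\log(1/\eps)})$. We prove a unique continuation estimate whose constant is roughly $\exp(K^{4/3})$. Since $4/3<2$, this is $\eps^{-o(1)}$.
\item[2.] If $Q_c$ is small then, outside a similar event, $\DD$ is close to an operator of bounded rank. The logarithmic singularity of $R_j$ rules this out. This step is a quantitative counterpart of \cite{GK}.
\item[3.] Clusters of any size may occur. We control their size by approximating the noise on small squares by rank-one perturbations, to which Minami's method applies.
\end{enumerate}

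Section \ref{s2} contains the representation of $\HH$ and the resolvent estimates. Section \ref{s3} treats unique continuation and the size of clusters. In Section \ref{s4} we prove the non-degeneracy of \eqref{Q} (Theorem \ref{nondeg}). Section \ref{s5} contains the main result (Theorem \ref{main}) and the proof of \eqref{rep}.

\section{Divergence-form representation of the operator \eqref{H}}\label{s2}

\subsection{Notation}
Throughout, $\alpha=3/4$ and $I$ is an arbitrary compact interval. Constants $C$ may depend on $\gamma$ and $I$ and change from line to line. We write $B_r(x)$ for a disc, $B_r=B_r(0)$, and $|c|$ for the Hilbert--Schmidt norm of a matrix. The inverse of $-\Delta$ on functions of mean zero is denoted by $G$. Near the diagonal, its kernel is $-\frac1{2\pi}\log|x-y|$ plus a smooth function.

For $W\in C^\alpha(\TT)$ put $\psi=e^W$ and $\sg=\psi^2$. Let $\HH_W$ be the self-adjoint operator with quadratic form $\int\sg|\nabla(u/\psi)|^2$ on $\psi H^1$. For smooth $W$ it equals $-\Delta+\Delta W+|\nabla W|^2$. We consider operators
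\begin{equation}\label{class}
\HH=\HH_W+V,\qquad \|W\|_{C^\alpha}\le1,\quad\|V\|_2\le K,\quad K\ge2 .
\end{equation}
Since $\|f\|_4^2\le C\|f\|_2\|f\|_{H^1}$, there is $A=CK^2$ such that $-\nabla\cdot\sg\nabla+\sg(V+A)$ is coercive and has an inverse $S:H^{-1}\to H^1$ of norm at most $C$. Then
\begin{equation}\label{R}
R:=(\HH+A)^{-1}=\psi S\psi .
\end{equation}
In particular, $\HH$ depends continuously on $(W,V)\in L^\infty\times L^2$ in the norm resolvent sense.

\subsection{The representation}
Let $\xi_L$ be the part of $\xi$ with Fourier modes $|k|\le L$, and let $c_L=\gamma^2\sum_{0<|k|\le L}|2\pi k|^{-2}$. The operator \eqref{H} is the norm resolvent limit in probability of $-\Delta+\xi_L+c_L$. We use the exponential transform of \cite{HL}, see also \cite{MZ}.

\begin{pro}\label{repr}
There is a version of $\HH$, defined on a set of full measure invariant under shifts by $L^2$, with the following properties.
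\begin{itemize}
\item[(i)] $\HH(\xi+h)=\HH(\xi)+h$ for all $h\in L^2$.
\item[(ii)] $\HH$ has the form \eqref{class}, where $\PP(K>x)\le Ce^{-x^2/C}$.
\item[(iii)] For any $a\in\RR$ and $\eta>0$, with positive probability $\HH=\HH_W+V$ with $\|W\|_{C^\alpha}+\|V-a\|_\infty\le\eta$.
\end{itemize}
\end{pro}

\begin{proof}
For $L<L'$ let $Y=-G(\xi_{L'}-\xi_L)$ and $Z=|\nabla Y|^2-(c_{L'}-c_L)$. The $k$-th Fourier coefficient of $Z$ lies in the second chaos and has variance at most $C\log(2+|k|)/(1+|k|^2)$. By hypercontractivity and dominated convergence, $(Y,Z)$ converges in probability in $C^{7/8}\times C^{-1/8}$ as $L'\to\infty$. The limit is independent of $\xi_L$ and tends to zero as $L\to\infty$.

When $(Y,Z)$ is small, the contraction principle gives a small $U\in C^{15/8}$ of mean zero and a small $b\in\RR$, both continuous in $(Y,Z)$, such that
\[
\Delta U=b-Z-2\nabla Y\cdot\nabla U-|\nabla U|^2 .
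\]
With $W=Y+U$ we obtain $-\Delta+\xi_{L'}+c_{L'}=\HH_W+\xi_L+c_L-b$. Letting $L'\to\infty$ proves (iii), because $\xi_L$ has full support among trigonometric polynomials of degree $L$.

Fix a large $L$ and a subsequence of $L'$ along which the convergence is almost sure. There is a compact set $\mathcal A\subset H^{-2}$ of positive probability on which the limit has the form \eqref{class} with a fixed constant $K_0$. For $\xi\in\mathcal A$ and $h\in L^2$, the approximations at $\xi+h$ converge to $\HH(\xi)+h$. By Borell's inequality \cite{Bor}, the complement of $\mathcal A+\{\|h\|_2\le x\}$ has probability at most $Ce^{-x^2/C}$. So (i) and (ii) hold on $\mathcal A+L^2$.
\end{proof}

\subsection{Resolvent estimates}
The next two lemmas are deterministic and hold for all operators \eqref{class}.

\begin{lem}\label{ell}
\begin{itemize}
\item[(i)] The norms of $R:L^{8/7}\to L^8$ and $R:L^2\to C^\alpha$ are at most $K^C$. So are $\NN(I)$ and the $C^\alpha$ norms of normalized eigenfunctions with eigenvalues in $I$.
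\item[(ii)] Consider a sequence of operators and of radii $\rho$ with $\rho K\to0$. Suppose that $(\HH-\la)u=g$ in $B_{2\rho}$, where $\la\in I$ and $\rho\|g\|_2\to0$. If the functions $u(\rho\,\cdot)$ are bounded in $L^2(B_2)$, then they are locally bounded and equicontinuous, and their limit points are harmonic.
\item[(iii)] The normalized ground state $\psi_*$ is positive and $\HH-\la_1=\HH_{\log\psi_*}$. If $\ph$ is a normalized eigenfunction with eigenvalue in $I$, then $\|\psi_*^{\pm1}\|_{C^\alpha}$ and $\|\ph/\psi_*\|_{C^{1,\alpha}}$ are at most $e^{CK}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The first bound follows from \eqref{R} and $H^1\subset L^8$. If $f=S(\psi g)$ with $g\in L^2$, then $Vf\in L^{8/5}\subset W^{-1,8}$. The $W^{1,8}$ estimate for H\"older coefficients and the embedding $W^{1,8}\subset C^\alpha$ give the second bound. The rest follows from $\ph=(\la+A)R\ph$ and $\|R\|_{HS}\le\|R\|_{L^2\to L^\infty}$.

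(ii) In the rescaled equation for $u/\psi$, the oscillation of the coefficient and the $L^2$ norms of the potential and the source tend to zero. Apply the Caccioppoli and De Giorgi--Nash--Moser estimates \cite[Ch.~8]{GT}.

(iii) We have $|\la_1|\le CK^2$, so Harnack's inequality holds with a fixed constant on discs of radius $1/(10K)$. A chain of such discs gives $\psi_*\ge e^{-CK}$. The identity is the ground state transform, which is valid because $\psi_*/\psi\in W^{1,8}$ is an invertible multiplier of $H^1$. The last bound is the Schauder estimate on discs of radius $e^{-CK}$.
\end{proof}

For $J\subset I$ let $\Pi_J=\ind_J(\HH)$ and $R_{\la,J}=(\HH-\la)^{-1}(1-\Pi_J)$.

\begin{lem}\label{green}
Let $(\la-t,\la+t)\subset J\subset I$. Then the norms of $R_{\la,J}:L^{8/7}\to L^8$ and $R_{\la,J}:L^2\to C^\alpha$ are at most $K^C/t$. If $|g|\le r^{-2}\ind_{B_r(x_0)}$ and $\int g=0$, then
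\[
\|Rg-Gg\|_8\le K^Cr^{1/2},\qquad \|R_{\la,J}g-Gg\|_8\le K^Ct^{-1}r^{1/2}.
\]
\end{lem}

\begin{proof}
Let $w=Gg$, $d=|x-x_0|$ and $\psi_0=\psi(x_0)$. Then $|w|\le Cr/(r+d)$ and $|\nabla w|\le Cr/(r+d)^2$. The function $e=S(\psi g)-w/\psi_0$ satisfies
\[
S^{-1}e=(\psi-\psi_0)g+\psi_0^{-1}\nabla\cdot\big((\sg-\psi_0^2)\nabla w\big)-\psi_0^{-1}\sg(V+A)w .
\]
The norms $\|d^\alpha g\|_{8/7}$, $\|d^\alpha\nabla w\|_2$ and $\|w\|_4$ are at most $Cr^{1/2}$. Hence $\|e\|_{H^1}\le K^Cr^{1/2}$. Since $Rg-w=\psi e+(\psi/\psi_0-1)w$, the bound on $Rg-Gg$ follows, and so does $\|Rg\|_2\le K^Cr^{1/2}$. By the spectral theorem, $R_{\la,J}=R+RBR$ with $\|B\|_{L^2\to L^2}\le K^C/t$. This gives the other assertions.
\end{proof}

\section{Unique continuation and the size of clusters}\label{s3}

\subsection{Quantitative unique continuation}
Unique continuation for \eqref{H} was proved by Moench \cite{Moe}. We need a version in which $K$ appears with an exponent smaller than $2$.

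\begin{pro}\label{ucp}
Let $\HH$ satisfy \eqref{class}, and let $\la\in I$, $T\ge4$, $s=e^{-T}$. Put $\Theta=CT^2(K^{4/3}+T^4)$ with $C$ large. If $\|u\|_2=1$ and $\|(\HH-\la)u\|_2\le e^{-\Theta}$, then
\[
\sup_{B_s(x)}|u|\ge e^{-\Theta}\qquad\text{for every } x\in\TT .
\]
\end{pro}

The proof requires the following lemma. It combines the classical weighted identity for $\bar\partial$ with a mollification of the coefficient, a device familiar from \cite{Bro}. We use coordinates $(t,\theta)$ on the cylinder $\RR\times\RR/2\pi\ZZ$ and write $\varpi=e^{\tau t^2}$.

\begin{lem}\label{carl}
Let $\sg^{\pm1}$ be positive and bounded in $C^\alpha$ by a fixed constant, and let $\|q\|_2\le CK$. Let $f\in H^1$ be real, supported in $\{1\le t\le T+2\}$, and satisfy $\nabla\cdot\sg\nabla f=qf+F_0+\nabla\cdot F_1$. Then, for $\tau\ge C(K^{4/3}+T^4)$,
\[
\|\varpi f\|_2\le C\big(\|\varpi F_0\|_{4/3}+\|\varpi F_1\|_2\big).
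\]
\end{lem}

\begin{proof}
Let $\mathsf A=\partial_t+i\partial_\theta-2\tau t$, so that $[\mathsf A^*,\mathsf A]=4\tau$. On each Fourier mode in $\theta$, $\mathsf A$ is the creation operator of a harmonic oscillator. Put $w=\varpi(\partial_t-i\partial_\theta)f$ and $y=\mathsf A(\mathsf A^*\mathsf A)^{-1}w$. Then $|w|=\varpi|\nabla f|$, and the Hermite expansion gives
\[
\mathsf A^*y=w,\qquad \|y\|_2\le\tau^{-1/2}\|w\|_2,\qquad\|\mathsf Ay\|_2\le2\|w\|_2 .
\]
Thus $\partial_ty$ and $(\partial_\theta+2i\tau t)y$ are bounded in $L^2$ by $C\|w\|_2$. By the diamagnetic inequality, so is $\nabla|y|$. Therefore
\[
\|y\|_4\le C\tau^{-1/4}\|w\|_2,\qquad
\|\varpi^{-1}\nabla(\varpi\bar y)\|_{L^2(1\le t\le T+2)}\le CT\tau^{1/2}\|w\|_2 .
\]
Also $\|w\|_2^2=\ip{w}{\mathsf A^*y}=-\int\nabla f\cdot\nabla(\varpi\bar y)$.

Let $\tilde\sg$ be a mollification of $\sg$ at scale $1/\tau$, so that $|\sg-\tilde\sg|\le C\tau^{-3/4}$ and $|\nabla\tilde\sg|\le C\tau^{1/4}$. Testing the equation with $\varpi\bar y/\tilde\sg$ yields
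\[
\|w\|_2\le C\big(T\tau^{-1/4}\|w\|_2+\tau^{-1/4}\|\varpi(qf+F_0)\|_{4/3}+T\tau^{1/2}\|\varpi F_1\|_2\big).
\]
The identity
\[
\|\varpi\partial_tf\|_2^2=\|\partial_t(\varpi f)\|_2^2+\|2\tau t\varpi f\|_2^2+2\tau\|\varpi f\|_2^2
\]
gives $\tau\|\varpi f\|_2+\|\nabla(\varpi f)\|_2\le C\|w\|_2$. Hence $\|\varpi qf\|_{4/3}\le CK\|\varpi f\|_4\le CK\tau^{-1/2}\|w\|_2$. Since $T\tau^{-1/4}$ and $K\tau^{-3/4}$ are small, the corresponding terms are absorbed, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ucp}]
Let $g=(\HH-\la)u$ and $\mathfrak s=\sup_{B_s(x)}|u|+\|g\|_2$. In the conformal coordinates $x+e^{-t}(\cos\theta,\sin\theta)$, the function $f=u/\psi$ solves
\[
\nabla\cdot\sg\nabla f=e^{-2t}\sg(V-\la)f-e^{-2t}\psi g .
\]
Apply Lemma \ref{carl} to $\chi f$, where $\chi(t)$ is supported in $[1,T+2]$ and equals $1$ on $[2,T+1]$. On $[1,2]$ use $\|f\|_{H^1}\le K^C$, and on $[T+1,T+2]$ use Caccioppoli's inequality. This gives
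\[
e^{9\tau}\|f\|_{L^2(3\le t\le T+1)}\le(KT)^C\big(e^{4\tau}+e^{\tau(T+2)^2}\mathfrak s\big).
\]
If $\mathfrak s\le e^{-\tau(T+2)^2}$, the $L^2$ norm of $u$ on $B_{e^{-3}}(x)$ is at most $Ce^{-4\tau}$. Interpolation with $\|u\|_{C^\alpha}\le K^C$ gives $|u|\le K^Ce^{-12\tau/7}\le e^{-\tau}$ on that disc.

Now repeat the argument with $T=4$, with $\tau/40$ in place of $\tau$, and with a centre within $e^{-4}$ of $x$. A bounded number of repetitions reaches every point. If the initial $\tau$ is a large multiple of $K^{4/3}+T^4$, we get $|u|<1$ on $\TT$, which contradicts $\|u\|_2=1$.
\end{proof}

\subsection{An a priori bound on clusters}
We use the following result of Graf and Vaghi \cite[Lemma 2]{GV}. If $Z$ is an $m\times m$ matrix with $\im Z>0$, then
\begin{equation}\label{gv}
\int_{\RR^m}\det\im(\diag v-Z)^{-1}\,dv\le\pi^m .
\end{equation}

\begin{pro}\label{cluster}
The probability that some subinterval of $I$ of length $t$ contains at least $m$ eigenvalues is at most $C_mt^{m/10-1}$.
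\end{pro}

\begin{proof}
Put $t=r^2$ and $\eta=r^{3/2}$. Consider squares $Q$ of side $r$ centred at the points of a grid of mesh comparable to $r^{1/10}$. We may assume that $K$ and all $|\ip{\xi}{r^{-1}\ind_Q}|$ are at most $\log(1/r)$, since the complement has probability $O(r^p)$ for every $p$. In this proof, $\lesssim$ ignores powers of $\log(1/r)$.

Suppose that $\ph_1,\dots,\ph_m$ are orthonormal eigenfunctions whose eigenvalues $E_i$ lie within $t$ of a point $E\in t\ZZ$. Since $\int\det(\ph_i(x_a))^2dx=m!$, there are points with $|\det(\ph_i(x_a))|\ge1$. Let $Q_a$ be the square nearest to $x_a$, and $e_a=r^{-1}\ind_{Q_a}$. By H\"older continuity,
\begin{equation}\label{det}
|\det(r^{-1}\ip{e_a}{\ph_i})|\ge3/4 .
\end{equation}
In particular, the squares are distinct. Put $v_a=r^{-1}\ip{\xi}{e_a}$ and
\[
B=\sum_av_a(\ind_{Q_a}-e_a\otimes e_a),\qquad
\HH'=\HH-B=\HH^0+\sum_av_a\,e_a\otimes e_a .
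\]
By Proposition \ref{repr}(i), $\HH^0$ is independent of $v$.

We have $\|Bu\|_2\lesssim r^{3/4}\|u\|_{C^\alpha}$ and $\|Bu\|_1\lesssim r^{7/4}\|u\|_{C^\alpha}$. Hence $R'=(\HH'+A)^{-1}=R(1-BR)^{-1}$ has norm $\lesssim1$ from $L^2$ to $L^\infty$, and by duality from $L^1$ to $L^2$. Let $P=\ind_{[E-\eta,E+\eta]}(\HH')$ and $z_i=(1-P)\ph_i$. Then $(\HH'-E_i)z_i=-(1-P)B\ph_i$, so that
\[
\|z_i\|_2\lesssim\eta^{-1}\|R'B\ph_i\|_2\lesssim r^{1/4},\qquad
\|z_i\|_\infty\lesssim\|(\HH'+A)z_i\|_2\lesssim r^{1/4}.
\]
Thus \eqref{det} holds for $P\ph_i$ with $1/2$ in place of $3/4$, and $\det\ip{e_a}{Pe_b}\ge r^{2m}/4$.

Let $\mathcal G_{ab}=\ip{e_a}{(\HH'-E-i\eta)^{-1}e_b}$. Since $\im(\HH'-E-i\eta)^{-1}\ge P/(2\eta)$, we obtain $\det\im\mathcal G\ge r^{m/2}/C_m$. On the other hand, for fixed $E$ and fixed squares, Krein's formula gives $\mathcal G=(\diag v-Z)^{-1}$, where $Z$ depends only on $\HH^0$ and $\im Z>0$. The $v_a$ are independent with densities at most $Cr$. By \eqref{gv}, $\EE\det\im\mathcal G\le C_mr^m$. Markov's inequality and a union bound over the $C_mr^{-m/5-2}$ choices of the squares and of $E$ complete the proof.
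\end{proof}

\section{Non-degeneracy of products of eigenfunctions}\label{s4}

Fix $N\ge1$ and define
\[
\mathfrak S_N=\inf\big\{\|Q_c\|_2+|[c,\Lambda]|\big\}.
\]
The infimum is over real orthonormal eigenfunctions $\ph_1,\dots,\ph_N$ with eigenvalues $E_1,\dots,E_N\in I$, and over symmetric $c$ with $|c|=1$. Here $\Lambda=\diag(E_j)$ and $\inf\varnothing=\infty$.

\begin{thm}\label{nondeg}
For every $p\ge1$, we have $\PP(\mathfrak S_N<\eps)\le C_{N,p}\,\eps^p$.
\end{thm}

The proof is based on Lemmas \ref{rank}, \ref{energy} and \ref{order}. Fix $p$, and call an event \emph{negligible} if its probability is $O(\eps^p)$. By Proposition \ref{repr}, outside a negligible event we may take $K=C_p\sqrt{\log(1/\eps)}$ in \eqref{class}, and we do so. We write $X\prec Y$ for $X\le\eps^{-o(1)}Y$, uniformly in the realization. In particular, $e^{CK}\prec1$. The parameter $\eps$ is always small.

\subsection{Small values force a variation of low rank}
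Let $\delta\in(0,1)$ be a number to be fixed in Subsection \ref{end}. A \emph{window} is a union $J$ of at most $N$ open intervals with endpoints in $\eps^{2\delta}\ZZ$, contained in the unit neighbourhood of $I$. There are $O(\eps^{-4N})$ windows. A window is \emph{admissible} if $\NN(J)\le N'$ and its endpoints are at distance at least $\eps^{2\delta}$ from the spectrum. By Proposition \ref{cluster} with $t=\eps^\delta$, we can fix $N'=N'(N,p,\delta)$ so that, outside a negligible event, any $N$ eigenvalues in $I$ lie in an admissible window.

For admissible $J$, let $\Phi=(\ph_j)$ be any orthonormal eigenbasis of $\operatorname{Ran}\Pi_J$, with eigenvalues $E_j$, and let $R_j=R_{E_j,J}$. For a homogeneous polynomial $P$ of degree $1$ or $2$, put
\[
\DD_Ph=\sum_j\partial_jP(\Phi)\,R_j(h\ph_j).
\]
For $P(z)=z^\top cz$ this is the operator $\DD$ of \eqref{D}.

\begin{lem}\label{rank}
Let $\eta=\eps^\theta$ with $10^5\delta\le\theta\le1$, and let $U\subset\TT$ be a deterministic open set. There is an integer $m$, independent of $\eps$ and $U$, such that the following holds outside a negligible event. If $J$ is admissible, the coefficients of $P$ are bounded by $1$, and $\|P(\Phi)\|_{L^2(U)}\le\eta$, then every $m$-dimensional subspace of $L^2$ contains $h\ne0$ with
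\[
\|\DD_Ph\|_{L^2(U)}\le\eta^{1/100}\|h\|_2 .
\]
\end{lem}

\begin{proof}
Put $b=\eta^{1/100}$ and $m'=m-N'^2$. Suppose that the conclusion fails at $\xi$ for some $J$ and $P$. Then the $m$-th singular value of $\ind_U\DD_P$ exceeds $b$.

\emph{Choice of coordinates.} By Lemma \ref{green}, the embedding $C^\alpha\subset H^{1/2}$ and duality, $\|\DD_Ph\|_2\le b^{-1}\|h\|_{H^{-1/2}}$. So the $m$-th singular value still exceeds $b/2$ on the span of the first $D\le Cb^{-8}$ real Fourier basis functions. Let $\mathcal Q$ be the orthogonal projection in $L^2(U)$ whose kernel consists of the homogeneous polynomials in $\Phi$ of the same degree as $P$. The $m'$-th singular value of $\mathcal Q\DD_P$ on that span exceeds $b/2$. Project onto the first $m'$ left singular vectors and select $m'$ columns of maximal determinant. By Cramer's rule, the other columns are combinations of these with coefficients bounded by $1$. We obtain a space $\mathcal X$ spanned by $m'$ basis functions with
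\begin{equation}\label{low}
\|\mathcal Q\DD_Ph\|_{L^2(U)}\ge b^5\|h\|_2/C_m\qquad(h\in\mathcal X).
\end{equation}

\emph{A local frame.} Fix $J$, $\mathcal X$, the degree of $P$, and the component of $\xi$ orthogonal to $\mathcal X$. Call a point of $\mathcal X$ bad if it leads to these data as above. Cut $\mathcal X$ into cubes of diameter $b^7$. In a cube containing a bad point $g_0$, put $u_i(g)=\Pi_J(g)\ph_i(g_0)$. By the Riesz formula, the derivatives of $\Pi_J(g):L^2\to L^\infty$ of order at most two are $\prec\eps^{-6\delta}$. Thus $u(g)$ is an almost orthonormal basis of $\operatorname{Ran}\Pi_J(g)$ throughout the cube.

At a bad point $g$ of the cube, write $P(\Phi)=\tilde P(u(g))$, where $\tilde P$ has bounded coefficients. We have
\[
\partial_h\Pi_J=-\sum_j\big(R_j(h\ph_j)\otimes\ph_j+\ph_j\otimes R_j(h\ph_j)\big).
\]
Hence $\mathcal Q\,\partial_h[\tilde P(u)]=-\mathcal Q\DD_Ph$ at $g$.

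\emph{Volume.} Replace $\tilde P$ by the nearest element $P'$ of an $\eta$-net of cardinality $O(\eta^{-N'^2})$, and let $F=P'(u)\in L^2(U)$. Then $\|F(g)\|\prec\eta$, the derivative of $F$ at $g$ obeys the lower bound \eqref{low} with a larger constant, and the second derivative of $F$ is at most $b^{-1}$ on the cube. By Taylor's formula, two bad points with the same $P'$ are at distance $\prec\eta b^{-5}=b^{95}$. So the bad points fill a fraction $\prec\eta^{-N'^2}b^{88m'}$ of each cube, and their Gaussian measure obeys the same bound. Summing over $J$ and $\mathcal X$ gives probability $\prec\eps^{-4N}\eta^{-N'^2}b^{80m'}$, which is negligible for large $m$.
\end{proof}

\subsection{Multiplication by the energy}
Put $\JJ c=\frac12(\Lambda c+c\Lambda)$. The next lemma lets us separate different eigenvalues.

\begin{lem}\label{energy}
Let $\eta=\eps^\theta$ with $10^5\delta\le\theta\le1$. Outside a negligible event, if $J$ is admissible, $|c|\le1/2$ and $\|Q_c\|_2\le\eta$, then $\|Q_{\JJ c}\|_2\prec\eta^{1/9000}$.
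\end{lem}

\begin{proof}
Let $\sg_*=\psi_*^2$, $f_j=\ph_j/\psi_*$ and $\mathcal L=\la_1-\sg_*^{-1}\nabla\cdot\sg_*\nabla$, so that $\mathcal Lf_j=E_jf_j$. Define the symmetric tensor $\mathsf T=\sum c_{ij}\nabla f_i\otimes\nabla f_j$. The product rule gives
\begin{equation}\label{prod}
2Q_{\JJ c}=2\la_1Q_c+2\sg_*\tr\mathsf T-\nabla\cdot\sg_*\nabla(Q_c/\sg_*).
\end{equation}
By Lemma \ref{ell}(iii) and interpolation, $\|Q_c/\sg_*\|_{C^1}\prec\eta^{1/4}$. We shall prove that
\begin{equation}\label{Tsmall}
|\mathsf T(x_0)|\prec\eta^{1/3000}\qquad\text{for all }x_0 .
\end{equation}
Then \eqref{prod} gives $\|Q_{\JJ c}\|_{H^{-1}}\prec\eta^{1/3000}$, and interpolation with $\|Q_{\JJ c}\|_{H^{1/2}}\prec1$ proves the lemma.

Let $r=\eta^{1/500}$ and $g=\vartheta((\cdot-x_0)/r)$, where $\vartheta$ is a unit vector of a fixed finite-dimensional subspace of $C_c^\infty(B_1)$. Let $\tilde\sg$ be a mollification of $\sg_*$ at scale $r^4$, and put $h=-\sg_*^{-1}\nabla\cdot(\tilde\sg\nabla g)$. Then $\|h\|_2\prec r^{-1}$, and the map $\vartheta\mapsto h$ is linear and injective. Write $(\cdot,\cdot)$ for the pairing of $L^2(\sg_*dx)$, and $\tilde R_j$, $\tilde\Pi$ for the operators $R_j$, $\Pi_J$ conjugated by $\psi_*$. In the weak sense,
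\[
hf_j=(\mathcal L-E_j)(gf_j)+b_j+e_j,\qquad b_j=2\nabla g\cdot\nabla f_j,\quad\|e_j\|_{H^{-1}}\prec r^3 .
\]
We use this identity in both factors of $(hf_i,\tilde R_j(hf_j))$. Up to an error $\prec r^3\eps^{-2\delta}$, the result is
\[
(hf_i,(1-\tilde\Pi)(gf_j))+(gf_i,(1-\tilde\Pi)b_j)+(E_j-E_i)(gf_i,\tilde R_jb_j)+(b_i,\tilde R_jb_j).
\]
The terms containing $\tilde\Pi$ are $\prec\|g\|_1\|\nabla g\|_1\prec r^3$. The third term is $\prec r^{5/2}\eps^{-2\delta}$ by Lemma \ref{green}. After summation against $c_{ij}$, what remains of the first two terms is
\[
\int hg\,Q_c+\int\sg_*g\nabla g\cdot\nabla(Q_c/\sg_*)\prec r^3 .
\]
In the last term, $\psi_*b_j$ differs from $2(\psi_*\nabla f_j)(x_0)\cdot\nabla g$ by a function $\prec r^{-1/4}\ind_{B_r(x_0)}$. Lemma \ref{green} allows us to discard this difference and to replace $R_j$ by $G$. Both errors are $\prec r^{9/4}\eps^{-2\delta}$. Altogether,
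\begin{equation}\label{form}
\Big|\ip{h}{\DD h}-8\sg_*(x_0)\,r^2\int_{\RR^2}\frac{k\cdot\mathsf T(x_0)k}{|k|^2}\,|\hat\vartheta(k)|^2dk\Big|\prec r^{9/4}\eps^{-2\delta}.
\end{equation}

For a nonzero tensor, the multiplier in \eqref{form} has a constant sign on an open symmetric cone. Take $m$ independent real functions with spectrum in this cone, approximate them by test functions, and dilate them into $B_1$. This gives an $m$-dimensional space on which the integral is a definite form. By compactness, finitely many such spaces serve all unit tensors with a common constant. In the space chosen for $\mathsf T(x_0)$, Lemma \ref{rank} provides a unit $\vartheta$ with $|\ip{h}{\DD h}|\prec\eta^{1/100}r^{-2}=r^3$. Therefore $|\mathsf T(x_0)|\prec r^{1/4}\eps^{-2\delta}$, which implies \eqref{Tsmall}.
\end{proof}

\subsection{The order of vanishing at a fixed point}

\begin{lem}\label{order}
Let $\eta=\eps^\theta$ with $10^8\delta\le\theta\le1$, and let $\eta'=\eta^{1/1000}$. There is $\beta\in(0,10^{-5}\theta)$ such that the following holds with $r=\eps^\beta$ outside a negligible event. If $J$ is admissible, $\la$ is an eigenvalue in $J$, $|a|=1$ and $|(\Lambda-\la)a|\le\eta$, then $u=a\cdot\Phi$ satisfies
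\[
\|u\|_{L^2(B_r)}>\eta' .
\]
\end{lem}

\begin{proof}
Let $m$ be given by Lemma \ref{rank} for $\eta'$, and put $d=m+N'$. Define $r$ by $r^{d+2}=\eta'^{1/200}$. This is not circular, since $m$ does not depend on $U=B_r$. We construct an $m$-dimensional space on which the conclusion of Lemma \ref{rank} fails for $P(z)=a\cdot z$.

\emph{Sources carried by the set where $u$ is not small.} Let $s=K^{-C_1}$ with $C_1$ large, and tile $\TT$ by squares $Q$ of side comparable to $s^4$. For discs of this size, $\Theta=o(\log(1/\eps))$ in Proposition \ref{ucp}. Since $\|u\|_{C^\alpha}\prec1$, each $Q$ contains a disc $D_Q$ with $|D_Q|^{-1}\prec1$ on which $|u|^{-1}\prec1$. Define
\[
\mathcal Pw=\sum_{Q\cap B_s=\varnothing}\frac{\ind_{D_Q}}{|D_Q|}\int_Qw,\qquad
\|w\|_*=\sup_xs^{-1}\|w\|_{L^2(B_s(x))}.
\]
The function $(1-\mathcal P)w$ equals $w$ on the squares meeting $B_s$, and has integral zero on every other square. Lemma \ref{ell}(i) and duality give
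\begin{equation}\label{RP}
\|R(1-\mathcal P)w\|_*\le K^C\big(\|w\|_{L^2(B_{2s})}+s^2\|w\|_1\big)\le K^Cs\|w\|_* .
\end{equation}

Let $Y$ be a harmonic polynomial of degree at most $d$, with $|Y|=\|Y\|_{L^2(B_1)}$. Let $\chi\in C_c^\infty(B_3)$ equal $1$ on $B_2$, and put $g=-\Delta[(\chi Y)(\cdot/s)]$. Then $g=0$ on $B_{2s}$ and $\|g\|_1\le C|Y|$. By \eqref{RP}, the equation
\[
v=R\mathcal Pg+(A+\la)R(1-\mathcal P)v
\]
has a unique solution, linear in $Y$. By \eqref{RP} and Lemma \ref{green},
\begin{equation}\label{close}
\|v-(\chi Y)(\cdot/s)\|_*\le K^Cs^{1/4}|Y|=o(|Y|).
\end{equation}
Moreover, $(\HH-\la)v=\mathcal P(g-(A+\la)v)$. The right-hand side vanishes on $B_s$ and equals $hu$, where $h$ is linear in $Y$ and $\|h\|_2\prec|Y|$.

\emph{Propagation to the scale $r$.} We use the usual three-annulus argument. Let $M(\rho)=\rho^{-1}\|v\|_{L^2(B_\rho)}$. We claim that, for $\rho\le s/2$,
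\[
M(2\rho)\le2^{d+1/2}M(\rho)\quad\Longrightarrow\quad M(\rho)\le2^{d+1/2}M(\rho/2).
\]
If this failed along a sequence $\eps\to0$, Lemma \ref{ell}(ii) would give a nonzero harmonic function with $M(2)/M(1)\le2^{d+1/2}\le M(1)/M(1/2)$. For a harmonic function, $M(\rho)^2=\sum a_k\rho^{2k}$ with $a_k\ge0$. By the Cauchy--Schwarz inequality the sum must have a single term, and then $k=d+1/2$, which is absurd. By \eqref{close}, the premise holds for $\rho=s/2$. Iterating, we get $\|v\|_{L^2(B_r)}\ge r^{d+2}|Y|$.

\emph{Conclusion.} The condition $\Pi_Jv=0$ leaves a space of polynomials $Y$ of dimension at least $m$. On this space $R_{\la,J}(hu)=v$, so $Y\mapsto h$ is injective. Since $R_j-R_{\la,J}=(E_j-\la)R_jR_{\la,J}$, we have
\begin{equation}\label{single}
\|\DD_Ph-R_{\la,J}(hu)\|_2\prec\eta\eps^{-4\delta}\|h\|_2 .
\end{equation}
Therefore $\eta'^{1/200}\|h\|_2\prec\|\DD_Ph\|_{L^2(B_r)}$ on an $m$-dimensional space. By Lemma \ref{rank}, $\|u\|_{L^2(B_r)}>\eta'$.
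\end{proof}

\subsection{Proof of Theorem \ref{nondeg}}\label{end}
Put
\[
\kappa=10^{-4},\quad\theta=\frac{\kappa^N}{6N},\quad\delta=10^{-8}\theta,\quad\eta=\eps^\theta,\quad\omega=\eta^3 .
\]
We remove the negligible events of Lemma \ref{energy} for the exponents $1,\kappa,\dots,\kappa^{N-1}$, of Lemma \ref{order} for $\theta$, and of Lemma \ref{rank} for $\theta$ and $U=\TT$. Let $r=\eps^\beta$, $\eta'$ and $m$ be the resulting parameters. By Proposition \ref{cluster}, we may also assume that intervals of length $2r^{1/16}$ centred in $I$ contain a bounded number of eigenvalues. Suppose that, along a sequence $\eps\to0$, some remaining realization has $\|Q_c\|_2+|[c,\Lambda]|<\eps$ with $|c|=1$. We derive a contradiction. Choose an admissible $J$ containing $E_1,\dots,E_N$, and extend $c$ by zero.

\emph{Step 1: reduction to one energy.} Let $c^0=c$ and $c^k=(\JJ-E_k)c^{k-1}$ for $1\le k\le N$. These matrices are bounded, and Lemma \ref{energy} gives $\|Q_{c^k}\|_2\le\eps^{\kappa^k}$ by induction. Since $\JJ$ multiplies $c_{ij}$ by $(E_i+E_j)/2$, we have $|[c^k,\Lambda]|\le C\eps$ and $|c^N|\le C\eps<\omega^N$. Take the first $k$ with $|c^k|\le\omega|c^{k-1}|$, so that $|c^{k-1}|\ge\omega^{N-1}$. Then $\tilde c=c^{k-1}/|c^{k-1}|$ and $\la=E_k$ satisfy
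\[
\|Q_{\tilde c}\|_2\le\omega,\qquad|(\Lambda-\la)\tilde c|\le2\omega .
\]
Replace by zero the eigenvalues of $\tilde c$ of modulus less than $\omega^{1/2}$, divide by $2$, and call the result $c$ again. Now
\begin{equation}\label{newc}
\tfrac14\le|c|\le\tfrac12,\qquad\|Q_c\|_2\le\eta,\qquad|(\Lambda-\la)a|\le\eta|a|\quad(a\in\operatorname{Ran}c).
\end{equation}

\emph{Step 2: blow-up.} Let $\mathcal C(x,y)=\Phi(x)^\top c\,\Phi(y)$ and $\mathfrak m(\rho)=\sup_{B_\rho\times B_\rho}|\mathcal C|$. By Lemma \ref{order} and \eqref{newc}, $\|\mathcal C\|_{L^2(B_r\times B_r)}\ge\eta'^2/4$, so $\mathfrak m(r)\ge\eta'^2$. Since $\mathfrak m\prec1$, there is $\rho\in[r,r^{1/2}]$ with $\mathfrak m(2\rho)\le2^{4/\beta}\mathfrak m(\rho)$. In each variable, $\|(\HH-\la)\mathcal C\|_2\prec\eta$. By Lemma \ref{ell}(ii), along a subsequence,
\[
\mathcal C(\rho x,\rho y)/\mathfrak m(\rho)\to\mathcal C_0(x,y)\qquad\text{uniformly on }B_1\times B_1 .
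\]
The limit is nonzero and harmonic in $x$.

Consider the operator on $L^2(B_1)$ given by
\[
\DD_0\vartheta(x)=-\frac1\pi\int_{B_1}\mathcal C_0(x,y)\log|x-y|\,\vartheta(y)\,dy .
\]
It has infinite rank. Indeed, $\mathcal C_0(\cdot,y)\not\equiv0$ for an open set of $y$. For these $y$, the function $\mathcal C_0(\cdot,y)\log|\cdot-y|$ fails to be smooth exactly at $y$. Such functions are linearly independent, and they belong to the closure of the range.

\emph{Step 3: the contradiction.} Let $J'=J\cup(\la-r^{1/16},\la+r^{1/16})$, so that $\NN(J')\le N''$ for a constant $N''$. Fix a space $\mathcal Y$ of bounded functions on $B_1$, of dimension $m+N(N''+1)$, on which $\DD_0$ is injective. For $\vartheta\in\mathcal Y$ put $h=\rho^{-2}\vartheta(\cdot/\rho)$.

The kernel $\mathcal C$ has rank at most $N$. Choosing a maximal minor and using Cramer's rule, we write
\[
\mathcal C(x,y)/\mathfrak m(\rho)=\sum_{b\le N}\chi_b(x)\zeta_b(y)\quad\text{on }B_\rho\times B_\rho,\qquad|\chi_b|,|\zeta_b|\le1 .
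\]
Require each $h\zeta_b$ to be orthogonal to the constants and to $\operatorname{Ran}\Pi_{J'}$. This leaves at least $m$ dimensions. By Lemma \ref{rank}, some unit $\vartheta$ satisfies these conditions and $\|\DD h\|_2\le\eta^{1/100}\rho^{-1}$. Hence
\begin{equation}\label{zero}
\|(\DD h)(\rho\,\cdot)\|_{L^2(B_1)}/\mathfrak m(\rho)\le\eta^{1/100}r^{-2}\eta'^{-2}\to0 .
\end{equation}
As in \eqref{single}, we may replace each $R_j$ in $\DD$ by $R_{\la,J}$ without affecting this limit. On $B_\rho$, the function $\DD h/\mathfrak m(\rho)$ then becomes
\[
2\sum_b\chi_bR_{\la,J}(h\zeta_b)=2\sum_b\chi_bR_{\la,J'}(h\zeta_b).
\]
By Lemma \ref{green} with $t=r^{1/16}\ge\rho^{1/8}$, replacing $R_{\la,J'}$ by $G$ changes the rescaled function by at most $K^C\rho^{1/8}$ in $L^2(B_1)$. Since $\int h\zeta_b=0$, the rescaled function is therefore $\DD_0\vartheta+o(1)$. But $\|\DD_0\vartheta\|_2$ is bounded below on the unit sphere of $\mathcal Y$. This contradicts \eqref{zero}. \qed

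\section{Smoothness of the density and level repulsion}\label{s5}

For a set $\mathcal I$ of multi-indices $i_1<\dots<i_n$, define a measure on $\WW_n$ by
\[
\mu_{\mathcal I}(B)=\sum_{i\in\mathcal I}\PP\big((\la_{i_1},\dots,\la_{i_n})\in B\big).
\]
It is locally finite by Lemma \ref{ell}(i). If $\mathcal I$ has one element, $\mu_{\mathcal I}$ is a joint law. If $\mathcal I$ contains all multi-indices, it is the $n$-point correlation measure $\mu_n$. We write $F\in C^\infty(\WW_n)$ if all derivatives of $F$ extend continuously to the closed chamber.

\begin{thm}\label{main}
For all $\gamma>0$, $n\ge1$ and $\mathcal I$, we have $\mu_{\mathcal I}=\VV F_{\mathcal I}\,dE$ with $F_{\mathcal I}\in C^\infty(\WW_n)$. The function $F_n$ corresponding to $\mu_n$ is strictly positive on $\WW_n$.
\end{thm}

\begin{cor}\label{cor}
The spectrum of $\HH$ is almost surely simple, and \eqref{rep} holds. For disjoint intervals $I_1,\dots,I_n\subset I$, the probability that each contains an eigenvalue is at most $C_n\prod_j|I_j|$.
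\end{cor}

\subsection{The law of an isolated cluster}
We use the notation of \cite{Nua}. A family of Wiener functionals $X$ depending on $t\in(0,1)$ is called \emph{tame} if $X\in\mathbb D^\infty$ and $\|D^lX\|_{L^q}\le C_{l,q}t^{-3l}$ for all $l\ge0$ and $q<\infty$. Tameness is preserved by products and by composition with smooth functions having bounded derivatives.

\begin{lem}\label{tame}
Let $f$ be supported in $I$, with $\|f\|_{C^j}\le C_jt^{-j}$ for all $j$. Then the Hilbert--Schmidt valued functional $f(\HH)$ and its trace are tame.
\end{lem}

\begin{proof}
Let $R_z=(\HH-z)^{-1}$ and $a_z=\|R_z\|_{L^2\to L^\infty}$. For bounded $z$ we have $a_z\le K^C/|\im z|$. By Proposition \ref{repr}(i), the $l$-th derivative of $R_z$ is, up to sign, a sum of $l!$ products $R_zh_1R_z\cdots h_lR_z$. For an orthonormal basis $(e_k)$, acting by multiplication, Parseval's identity gives $\sum_k\|R_ze_kB\|_{HS}^2\le a_z^2\|B\|_{HS}^2$. Hence $\|D^lR_z\|_{HS}\le C_la_z^{l+1}$. The Helffer--Sj\"ostrand formula now gives $\|D^lf(\HH)\|_{HS}\le K^{C_l}t^{-l-2}$ for $l\ge1$, while $\|f(\HH)\|_{HS}\le K^C$. A functional which is smooth along Cameron--Martin shifts, and whose derivatives have all moments, belongs to $\mathbb D^\infty$ \cite{Sug}. Finally, $\tr f(\HH)=\ip{f(\HH)}{f_0(\HH)}_{HS}$ for a fixed cutoff $f_0$ equal to $1$ on $I$.
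\end{proof}

\begin{lem}\label{dens}
Let $J\subset I$ be a finite union of intervals, and let $w\in[0,1]$ be tame. Suppose that on $\{w\ne0\}$ we have $\NN(J)=N$, and that $\partial J$ is at distance at least $t/C$ from the spectrum. Then, under $w\,d\PP$, the ordered eigenvalues in $J$ have density $\VV\varrho$, where
\[
\varrho\in C_c^\infty(\RR^N),\qquad\|\varrho\|_{C^k}\le C_kt^{-24(k+N^2+1)} .
\]
\end{lem}

\begin{proof}
We express the cluster in a random frame. Let $\zeta_1,\dots,\zeta_N$ be auxiliary independent standard white noises. Let $f$ be a mollification of $\ind_J$ at scale $t/(2C)$, and put
\[
y_i=f(\HH)\zeta_i,\qquad X_{ij}=\ip{y_i}{y_j},\qquad Y_{ij}=\ip{y_i}{\HH y_j}.
\]
These functionals are tame. Let $\chi\ge0$ be a smooth cutoff near the identity matrix, and let $\pi$ be smooth and compactly supported, with $\pi(X)=X^{-1/2}$ near $\operatorname{supp}\chi$. Then
\[
\bar w=w\chi(X),\qquad u=y\,\pi(X),\qquad M=\pi(X)Y\pi(X)
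\]
are tame. On $\{\bar w\ne0\}$, $u$ is an orthonormal basis of $\operatorname{Ran}\Pi_J$ and $M$ is the matrix of $\HH$ in this basis. Given $\xi$, the matrix $X$ is Wishart, and $yX^{-1/2}$ is Haar distributed and independent of $X$. Thus the law of $M$ under $\bar w\,d\PP$ is invariant under orthogonal conjugation. Up to a constant factor, its eigenvalue law is the one in the statement.

Let $c$ be symmetric with $|c|=1$, and work on $\{\bar w\ne0\}$. For antisymmetric $\Omega$, the variation $u\Omega X^{1/2}$ of $\zeta$ leaves $X$ fixed to first order and varies $M$ by $[M,\Omega]$. Therefore $|[c,M]|\le C\|D\tr(cM)\|$. A variation $h$ of $\xi$ varies $\tr(cM)$ by
\[
\Big\langle h,\sum c_{ij}u_iu_j\Big\rangle+\tr\big([c,M]\Omega_h\big),\qquad(\Omega_h)_{ij}=\ip{u_i}{\partial_hu_j}.
\]
Hence $\mathfrak S_N\le C(1+\|Du\|)\|D\tr(cM)\|$. By Theorem \ref{nondeg}, the Malliavin matrix $\Gamma$ of $M$ satisfies $\|\ind_{\bar w\ne0}\Gamma^{-1}\|_{L^q}\le C_qt^{-6}$. Differentiating the inverse gives $\|\ind_{\bar w\ne0}D^l\Gamma^{-1}\|_{L^q}\le C_{l,q}t^{-6-15l}$.

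The derivatives of $\bar w$ vanish almost everywhere on $\{\bar w=0\}$. So we may integrate by parts as in \cite[\S2.1]{Nua}, first with $\Gamma+\epsilon$ in place of $\Gamma$ and then letting $\epsilon\to0$. Each step replaces a weight $Z$ by the divergence of $Z\Gamma^{-1}DM$. If the $\mathbb D^{l,q}$ norms of $Z$ are $O(t^{-a-15l})$, then by Meyer's inequalities those of the new weight are $O(t^{-a-24-15l})$. After $k+N^2+1$ steps, Fourier inversion gives the stated $C^k$ bound for the density of $M$. Weyl's integration formula completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}: smoothness}
Fix $k$ and a simplex $\mathcal K=\WW_n\cap[-a,a]^n$, and take $I=[-a-1,a+1]$. Let $m$ be large and $t$ small.

Divide each interval $I_l=[lt,(l+1)t]$ into $m$ equal parts. For a part with centre $y$, let $f_y\ge0$ be a bump function supported in this part and equal to $1$ on its middle half. Put $b_y=\vartheta(\tr f_y(\HH))$, where $\vartheta$ is smooth with values in $[0,1]$, $\vartheta(0)=1$, and $\vartheta=0$ on $[1/2,\infty)$. Define
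\[
w_y=b_y\prod_{y'\in I_l,\ y'<y}(1-b_{y'}).
\]
These weights are tame. Their sum over $y\in I_l$ is at most $1$, and equals $1$ if $\NN(I_l)<m$. If $w_y\ne0$, then $y$ is at distance at least $t/(4m)$ from the spectrum.

Take a smooth partition of unity $\sum_l\chi(E/t-l)=1$ with $\chi\ge0$ supported in $(-1,1)$. Given $l_1,\dots,l_n$, choose centres $y_j^-\in I_{l_j-2}$ and $y_j^+\in I_{l_j+1}$, and put $J=\bigcup_j(y_j^-,y_j^+)$. For $N\le4nm$ and a family $\mathfrak p$ of $n$-element subsets of $\{1,\dots,N\}$, let $\Omega_{N,\mathfrak p}$ be the following event: $\NN(J)=N$, and $\mathfrak p$ lists the tuples of eigenvalues in $J$ whose labels belong to $\mathcal I$. The weight
\[
w=\ind_{\Omega_{N,\mathfrak p}}\prod_jw_{y_j^-}w_{y_j^+}
\]
is tame. Indeed, under small $L^2$ shifts of any given $\xi$, either the indicator is constant or the product vanishes.

Apply Lemma \ref{dens}. For each tuple in $\mathfrak p$, integrate out the other $N-n$ eigenvalues. The Vandermonde product of all $N$ variables is $\VV(E)$ times a polynomial. A variable lying between $E_j$ and $E_{j+1}$ can be written as $E_j+z(E_{j+1}-E_j)$, where $E_0$ and $E_{n+1}$ are the endpoints of $I$. The domain of the variables $z$ does not depend on $E$. So the marginal density is $\VV(E)$ times a smooth function obeying the bounds of Lemma \ref{dens}.

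Multiply by $\prod_j\chi(E_j/t-l_j)$ and sum over the $O(t^{-n})$ choices. We obtain a measure $\VV F^t\,dE\le\mu_{\mathcal I}$ on $\mathcal K$ with
\[
\|F^t\|_{C^{k'}(\mathcal K)}\le C_{k',m}\,t^{-24k'-C_m}\qquad\text{for all }k' .
\]
Mass is lost only if some $I_l\subset I$ contains at least $m$ eigenvalues. By Proposition \ref{cluster} and the Cauchy--Schwarz inequality, the lost mass is $O(t^{m/20-1})$.

We conclude by interpolation, in the spirit of \cite{BC}. For $0<\rho\le1$ and $k'>k$,
\[
\|F\|_{C^k(\mathcal K)}\le C_{k'}\Big(\rho^{-k-n^2}\int_{\mathcal K}|F|\,\VV+\rho^{k'-k}\|F\|_{C^{k'}(\mathcal K)}\Big).
\]
To see this, note that within distance $\rho$ of any point of $\mathcal K$ there is a ball of radius $\rho/C$ in $\mathcal K$ on which $\VV\ge\rho^{n(n-1)/2}/C$, and compare $F$ there with its Taylor polynomial. Apply the inequality to $F^t-F^{t/2}$ with $\rho=t^{48}$. Choosing first $m$ and then $k'$ large, we get $\|F^t-F^{t/2}\|_{C^k}\le Ct$. Thus $F^{2^{-j}}$ converges in $C^k(\mathcal K)$, while $\VV F^{2^{-j}}dE\to\mu_{\mathcal I}$ in total variation on $\mathcal K$. Since $k$ and $\mathcal K$ are arbitrary, the first assertion follows. \qed

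\subsection{Proof of Theorem \ref{main}: positivity}
Fix $E\in\WW_n$. We split an isolated multiple eigenvalue of $-\Delta$.

Given $L\ge5$, choose distinct primes $p_j\equiv3\pmod4$ with $p_j>L$, for $0<|j|\le L$. By the Chinese remainder theorem and Dirichlet's theorem, there is a prime $q>5$ with $q\equiv1\pmod4$ such that $\nu=5^nq$ satisfies $\nu+j\equiv p_j\pmod{p_j^2}$ for all these $j$. No such $\nu+j$ is a sum of two squares. The circle $|k|^2=\nu$ contains exactly $N=4(n+1)$ pairs of lattice points $\pm k_i$.

Let $M_0=\diag(E_1,\dots,E_n,0,\dots,0)$ be of size $N$, and let $b=|M_0|+2$. Write $\mathrm c_k(x)=\cos2\pi k\cdot x$. For symmetric $M$ with $|M-M_0|\le1$ put
\[
h_M=b+2\sum_i(M_{ii}-b)\,\mathrm c_{2k_i}+\sum_{i<j}M_{ij}\big(\mathrm c_{k_i-k_j}+\mathrm c_{k_i+k_j}\big).
\]
A circle has at most two chords equal to a given nonzero vector, and they are antipodal. So these frequencies are distinct, even up to sign. Consequently, the compression of $h_M$ to the eigenspace of $-\Delta$ at $4\pi^2\nu$ is the direct sum of $M$ on the cosines and $\diag(2b-M_{ii})$ on the sines. The first block has its spectrum in $[1-b,b-1]$, and the second in $[b+1,\infty)$.

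The norm $\|h_M\|_\infty$ is bounded independently of $L$, while the other eigenvalues of $-\Delta-4\pi^2\nu$ have modulus greater than $L$. Take $L$ large, and then apply Proposition \ref{repr}(iii) with $a=-4\pi^2\nu$ and $\eta$ small. We obtain an event $\mathcal A$ of positive probability on which $\HH+h_M$ has exactly $N$ eigenvalues in $(-b,b)$, and no spectrum within $1/2$ of $\pm b$. Project the cosines onto the corresponding spectral subspace and orthonormalize them. The matrix $\tilde M$ of $\HH+h_M$ in this basis satisfies $|\tilde M-M|\le1/2$, and $M\mapsto\tilde M$ is Lipschitz uniformly on $\mathcal A$.

By Brouwer's theorem, the image of this map contains the ball of radius $1/2$ about $M_0$. By the Lipschitz bound, the push-forward of Lebesgue measure dominates a fixed multiple of Lebesgue measure on this ball. Shrink $\mathcal A$ so that the variables $\ip{\xi}{h_M}$ are bounded on it. The Cameron--Martin formula gives $\EE\Psi(\xi)\ge C^{-1}\EE[\ind_{\mathcal A}\Psi(\xi+h_M)]$ for all $\Psi\ge0$. Average over $M$, apply Weyl's formula, and integrate out $N-n$ eigenvalues. This yields $\mu_n\ge C^{-1}\VV\,dE'$ near $E$. As $F_n$ is continuous, $F_n(E)>0$. \qed

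\begin{proof}[Proof of Corollary \ref{cor}]
The spectrum is simple because $\mu_2$ does not charge the diagonal. The bound for disjoint intervals holds because $\VV F_n$ is locally bounded. For $\NN=\NN([E,E+s])$, Theorem \ref{main} gives
\[
\EE\binom{\NN}{n}=s^{n(n+1)/2}\big(F_n(E,\dots,E)+O(s)\big)\int_{\WW_n\cap[0,1]^n}\VV .
\]
Now \eqref{rep} follows from $\binom{\NN}{n}-n\binom{\NN}{n+1}\le\ind_{\NN\ge n}\le\binom{\NN}{n}$.
\end{proof}

\begin{rem}
Our argument does not cover dimension three. There the function $W$ has H\"older regularity below $1/2$, and Lemma \ref{carl}, which also uses the complex structure, is not available.
\end{rem}

\end{document}
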